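\documentclass[10pt]{amsart}
\usepackage{palatino}
\usepackage{amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sch}{\mathfrak s}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title[The Largest Crossing of a Random Closed Geodesic]{A Tracy--Widom Law for the Largest Crossing of a Random Closed Geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Draw a closed geodesic uniformly from those of word length $n$ on a negatively curved surface with boundary, and let $D$ be the largest number of its lifts that cross one another pairwise. This is the dimension of the cube complex dual to the geodesic. We prove that $D$ differs from an explicit multiple of $\sqrt n$ by a quantity of order $n^{1/6}$, and that the limit law is the Tracy--Widom distribution of the largest eigenvalue of a real symmetric random matrix. We also prove that $D$ is asymptotically independent of the number of self-intersections, whose fluctuations are Gaussian.
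\end{abstract}

\maketitle

\section{Fluctuations of the Largest Crossing}\label{sec:intro}

Let $\Sigma$ be a compact, oriented, negatively curved surface with nonempty geodesic boundary and Euler characteristic $1-r\le -1$, and fix $r$ disjoint arcs that cut it into a polygon. Listing the arcs that a loop crosses identifies $\pi_1(\Sigma)$ with the free group $F$ on $r$ letters, and oriented closed geodesics with reduced cyclic words. Let $\gamma_n$ be uniformly distributed among the closed geodesics whose word has length $n$. Chas and Lalley \cite{CL} proved that its number $N(\gamma_n)$ of self-intersections satisfies
\begin{equation}\label{eq:CL}
 \frac{N(\gamma_n)-\kappa_\Sigma n^2}{\sigma_\Sigma\, n^{3/2}}\Longrightarrow \mathrm{Normal}(0,1),
\end{equation}
with explicit positive constants $\kappa_\Sigma,\sigma_\Sigma$. For geodesics sampled by Riemannian length on a closed surface, the limit laws found by Lalley \cite{L1,L2} are Gaussian laws or limits of Gaussian quadratic forms. All of these results concern sums over \emph{pairs} of strands, and they rest on the central limit theorem. The subject of this paper is the number of strands that cross \emph{all at once}. It turns out to obey a law from a different universality class.

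\begin{definition}
The \emph{largest crossing} $D(\gamma)$ of a closed geodesic $\gamma$ is the greatest number of lifts of $\gamma$ to the universal cover such that every two of them cross.
\end{definition}

Two lifts cross exactly when their ends are linked at infinity, so $D(\gamma)$ does not depend on the metric. It equals $1$ when $\gamma$ is simple. In general it is the dimension of Sageev's cube complex dual to $\gamma$; see \cite{Sa,AG}. Put
\begin{equation}\label{eq:s}
 q=2r-1,\qquad s=s_n=\sqrt{4rn/q}.
\end{equation}
Let $F_1$ be the GOE Tracy--Widom distribution function \cite{TW}. By a theorem of Ferrari and Spohn \cite{FS}, $F_1(x)=\det(I-\mathcal A_x)$, where $\mathcal A_x$ is the trace class operator on $L^2(0,\infty)$ with kernel $\Ai(x+\xi+\eta)$.

\begin{theorem}\label{thm:main}
For every real $x$,
\[
 \lim_{n\to\infty}\PP\left\{D(\gamma_n)\le s_n+\tfrac12\, x\, s_n^{1/3}\right\}=F_1(x).
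\]
\end{theorem}

On a pair of pants or a one-holed torus, for instance, $D(\gamma_n)$ is $\sqrt{8n/3}$ plus $\frac12(8n/3)^{1/6}$ times an approximately Tracy--Widom variable. One might expect a geodesic with unusually many self-intersections to have an unusually large crossing. At the scale of the fluctuations it does not.

\begin{theorem}\label{thm:indep}
The random variable in \eqref{eq:CL} and the random variable $2s_n^{-1/3}(D(\gamma_n)-s_n)$ converge jointly in distribution, and their limits are independent.
\end{theorem}

We know of no earlier result on the fluctuations of $D$. The closest is the theorem that among $m$ \emph{independent} uniform chords of a circle, the largest pairwise crossing family has size $\sqrt{2m}$, with GOE fluctuations on the scale $\frac12(2m)^{1/6}$. It combines a bijection of Chen, Deng, Du, Stanley and Yan \cite{CDDSY} with asymptotics of Baik and Rains \cite{BR}; see also \cite{BJ}. It suggests the constant in \eqref{eq:s}. Exactly $n$ lifts of a primitive $\gamma_n$ pass through a given copy of the polygon. Each looks like a uniform chord conditioned on joining two different arcs of the $2r$, an event of probability $q/2r$, so one should take $m=2rn/q$. But these $n$ chords are very far from independent. They are all read off from one word, which carries $O(n)$ bits of information, whereas a random matching carries about $n\log_2 n$.

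The proof does not compare the two models. It uses the Robinson--Schensted--Knuth correspondence (section~\ref{sec:diagrams}) to express the law of $D$, for a random \emph{multi}curve, as an integral over the compact symplectic group (section~\ref{sec:exact}). For chords in a disc, the connection between crossings and the symplectic group is classical; we use it in the form given by Jonsson and Welker \cite{JW} and Krattenthaler \cite{Kr}. The integral is evaluated asymptotically in section~\ref{sec:weak}. Unitary integrals of a similar kind occur in gauge theory \cite{AMMPV}, where it is a familiar idea that their phase transition is driven by the first trace. Section~\ref{sec:single} passes from multicurves to a single geodesic and proves both theorems.

The exact formula depends on sampling by word length. We have no analogue of Theorem~\ref{thm:main} for sampling by Riemannian length or for closed surfaces.

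\section{Chord Diagrams}\label{sec:diagrams}

\subsection{Knuth moves}
Write $P(\sigma),Q(\sigma)$ for the insertion and recording tableaux of a permutation $\sigma$. If three consecutive entries of $\sigma$ are not monotone, the one with the intermediate value stands at an end of the triple, and the \emph{Knuth move} on this triple exchanges the other two. On a monotone triple the move does nothing. We use the following standard facts \cite[Ch.~7 and Appendix~1]{St}, \cite{Ha}. Two permutations are connected by Knuth moves if and only if they have the same $P$. One has $P(\sigma^{-1})=Q(\sigma)$, and $\sigma$ has the same descents as $Q(\sigma)$. Finally, Knuth moves on $\sigma$ commute with Knuth moves on $\sigma^{-1}$.

Fix finitely many disjoint arcs of an oriented circle, called \emph{blocks}. A \emph{diagram} $M$ is a finite set of chords with distinct endpoints, each chord joining two different blocks. Only the order of the endpoints in each block matters. Let $D(M)$ be the greatest number of pairwise crossing chords.

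The orientation orders both a block $B$ and its complement. Define a permutation $\sigma_B$ by letting $\sigma_B(i)$ be the rank of the far end of the chord at the $i$th point of $B$, among the far ends of all chords from $B$. Two chords from $B$ cross exactly when $\sigma_B$ is increasing on them. A \emph{move at $B$} is a Knuth move on $\sigma_B$, carried out by exchanging two adjacent endpoints in $B$. Diagrams connected by moves are \emph{equivalent}, written $M\sim M'$.

\begin{lemma}\label{lem:knuth}
\begin{enumerate}
\item[(a)] The following are constant on each equivalence class: $D(M)$; the shape of each $Q(\sigma_B)$; and, for any two blocks, the shape of the permutation formed by the chords joining them.
\item[(b)] The map $M\mapsto(Q(\sigma_B))_B$ is a bijection from a class onto the set of all tuples of standard tableaux of these shapes.
\item[(c)] If two equivalent diagrams have the same $Q(\sigma_C)$ for all $C\ne B$, then they have the same $P(\sigma_B)$.
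\end{enumerate}
\end{lemma}

\begin{proof}
Consider a nontrivial move at $B$. Let $x,y$ be the chords whose endpoints are exchanged and $z$ the third chord of the triple. The far end of $z$ lies between those of $x$ and $y$, so $z$ crosses exactly one of them, say $x$. Any other chord that crosses both $x$ and $y$ separates the triple from their far ends, and hence crosses $z$. In a pairwise crossing family containing $x$ and $y$ we may therefore replace $y$ by $z$. Since the move affects only whether $x$ crosses $y$, it preserves $D$.

Let $C\neq B$. Unless $x$ and $y$ both end in $C$, the move changes neither $\sigma_C$ nor the permutation between $B$ and $C$. If both end in $C$, then so does $z$. In that case $\sigma_C^{-1}$ and the permutation from $B$ to $C$ each undergo a Knuth move. Thus $Q(\sigma_C)$ is always unchanged. This proves (a) and the surjectivity in (b).

Next we show that a move on a triple in $B$ commutes with a move on a triple in $C$. If at most one chord joins the two triples, neither move changes the order of the far ends of the other triple, and the claim is clear. Otherwise there are three or four chords meeting the triples. Encode them as a permutation whose positions are read in the first triple and whose values are read in the second. A chord that misses the first triple is placed first or last, according to the side of that triple on which it ends as seen from $C$. A chord that misses the second triple is given the least or greatest value by the same rule. The two moves are then Knuth moves on this permutation and on its inverse, so they commute.

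Any sequence of moves can therefore be sorted by blocks, in any order of the blocks. A sequence of moves at $C$ that restores $Q(\sigma_C)$ restores $\sigma_C$, and hence the diagram. This gives injectivity in (b). It also shows that the diagrams in (c) differ by moves at $B$ alone.
\end{proof}

\subsection{Gluing}
Divide the blocks into two families of consecutive blocks, called sides $1$ and $2$. From a diagram $M$ form $M^1$ by erasing the chords with both ends on side $2$ and merging side $2$ into a single block $E_1$. Form $M^2$, with merged block $E_2$, symmetrically. The pair $(M^1,M^2)$ determines $M$, and
\begin{equation}\label{eq:inverse}
 \sigma_{E_2}=\sigma_{E_1}^{-1}.
\end{equation}

\begin{lemma}\label{lem:glue}
If $M^1\sim \tilde M^1$ and $M^2\sim\tilde M^2$, then $M\sim\tilde M$.
\end{lemma}

\begin{proof}
A move on $M$ at a block of side $1$ is also a move on $M^1$. It leaves $M^2$ unchanged unless both exchanged chords run to side $2$. In that case the third chord does too, and $M^2$ undergoes a move at $E_2$. So moves on $M$ preserve the classes of $M^1$ and $M^2$.

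By Lemma~\ref{lem:knuth}(b) we may thus assume that $M$ and $\tilde M$ have the same $Q(\sigma_C)$ for every original block $C$. By Lemma~\ref{lem:knuth}(c) they then have the same $P(\sigma_{E_1})$ and the same $P(\sigma_{E_2})$. By \eqref{eq:inverse} these tableaux are $Q(\sigma_{E_2})$ and $Q(\sigma_{E_1})$. Lemma~\ref{lem:knuth}(b) now gives $M^i=\tilde M^i$ for $i=1,2$, and so $M=\tilde M$.
\end{proof}

\subsection{Counting the classes}
The \emph{type} of a class is the tuple of partitions $(\lambda_B)$, where $\lambda_B$ is the \emph{transpose} of the shape of $Q(\sigma_B)$. Let $\Sp(2k)$ be the compact group of $2k\times 2k$ symplectic matrices, with Haar probability measure $dg$. Write $\ell(\lambda)$ for the number of rows of $\lambda$. Let $\chi_\lambda$ be the character of the irreducible representation $V_\lambda$ of $\Sp(2k)$ if $\ell(\lambda)\le k$, and zero otherwise.

\begin{lemma}\label{lem:count}
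The number $c_k(\lambda)$ of classes of type $\lambda=(\lambda_B)$ with $D\le k$ is $\int_{\Sp(2k)}\prod_B\chi_{\lambda_B}\,dg$.
\end{lemma}

\begin{proof}
Place $m$ vertices in each block, with $m$ large, and attach a variable to each vertex. Call an edge between two vertices \emph{short} if both lie in one block. Let $Z$ be the generating function, by vertex degrees, of the loopless multigraphs with no short edge and no $k+1$ pairwise crossing edges. (Edges with a common vertex do not cross.) We compute $Z$ in two ways.

First, split each vertex into consecutive points in such a way that the edges at that vertex do not cross. This identifies the multigraphs having degree sequence $d_B$ in each block $B$ with the diagrams for which $\sigma_B$ decreases along consecutive runs of lengths $d_B$. The identification preserves crossings. By Lemma~\ref{lem:knuth}(b), a class of type $\lambda$ contains $\prod_B K_{\lambda_B,d_B}$ such diagrams, where $K$ denotes the Kostka numbers. Hence, with $\sch_\lambda$ the Schur functions and $x_B$ the variables of $B$,
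\[
 Z=\sum_\lambda c_k(\lambda)\prod_B\sch_{\lambda_B}(x_B).
\]

Second, attach a vector $v_i\in\mathbb C^{2k}$ to each vertex, and let $\mathcal R$ be the ring of symplectic invariants of these vectors. By the fundamental theorems of invariant theory \cite{GW}, $\mathcal R$ is generated by the pairings $X_{ij}=\omega(v_i,v_j)$, and the relations are generated by the Pfaffians on $2k+2$ vertices. Monomials in the $X_{ij}$ are multigraphs. Jonsson and Welker \cite[Theorem 2.1]{JW} proved that these Pfaffians form a Gr\"obner basis for a term order in which each has the pairwise crossing matching as its leading term. So the \emph{standard} monomials, those without $k+1$ pairwise crossing edges, form a basis of $\mathcal R$.

If a monomial contains a short edge, then so does every monomial obtained from it by one Pfaffian reduction. This is clear if the short edge is not among the $k+1$ crossing edges being replaced. If it is among them, then each of the other $k$ has an end in the same block. That block then contains at least $k+2$ of the $2k+2$ vertices, so every matching of them has a short edge. It follows that the ideal $\mathcal J$ generated by the short edges is spanned by the standard monomials with a short edge. Thus $Z$ is the Hilbert series of $\mathcal R/\mathcal J$.

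Since taking invariants is exact, $\mathcal R/\mathcal J$ is the invariant part of a tensor product of copies, one for each block, of
\[
 \mathbb C[v_1,\dots,v_m]/(\omega(v_i,v_j))\;\cong\bigoplus_{\ell(\lambda)\le k}\mathbb S_\lambda(\mathbb C^m)\otimes V_\lambda .
\]
This isomorphism is Weyl's decomposition of the traceless tensors \cite[\S17.3]{FH}. Therefore $Z=\sum_\lambda\big(\int\prod_B\chi_{\lambda_B}dg\big)\prod_B\sch_{\lambda_B}(x_B)$. Compare coefficients.
\end{proof}

\section{The Exact Law for Multicurves}\label{sec:exact}

\subsection{Multicurves and their strands}
A \emph{multicurve} $\Gamma$ is a finite multiset of nontrivial conjugacy classes of $F$, each taken up to inversion. Its length is the sum of their word lengths. Equivalently, $\Gamma$ assigns to each primitive unoriented class $\delta$ a partition $\mu(\delta)$, whose parts are the exponents of the powers of $\delta$ occurring in $\Gamma$.

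The Cayley tree of $F$ is embedded in the universal cover of $\Sigma$. This gives its ends an $F$-invariant cyclic order, in which the ends beyond any edge form an interval. Lifts of closed geodesics correspond to axes in the tree, and distinct axes have no end in common. For each $\delta$ choose an orientation and a permutation $\pi$ of shape $\mu(\delta)$. Replace every axis of $\delta$ by $|\mu(\delta)|$ numbered \emph{strands}, and refine the cyclic order so that strand $i$ has rank $i$ at the forward end and rank $\pi(i)$ at the backward end. Two strands cross if their ends are linked. Let $D(\Gamma)$ be the greatest number of pairwise crossing strands. For a single primitive geodesic this is the largest crossing defined above.

For a finite subtree $Y$, the strands meeting $Y$ form a diagram $M_Y(\Gamma)$, with one block for each edge leaving $Y$. Write $M(\Gamma)$ when $Y$ is the base vertex $o$. This diagram has $2r$ blocks, indexed by the letters and their inverses, and the number of its chords is the length of $\Gamma$. Crossing strands share a vertex, and finitely many pairwise intersecting subtrees of a tree have a common vertex, which can be translated to $o$. Hence
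\begin{equation}\label{eq:helly}
 D(\Gamma)=D(M(\Gamma)).
\end{equation}

Let $a_n$ be the number of multicurves of length $n$. The transition matrix for reduced words has eigenvalues $q$, $1$, $-1$ with multiplicities $1$, $r$, $r-1$. So the zeta function of the primitive oriented classes is
\[
 \zeta(t)=\big[(1-t^2)^{r-1}(1-t)(1-qt)\big]^{-1}.
\]
No nontrivial element of $F$ is conjugate to its inverse, and therefore
\begin{equation}\label{eq:an}
 \sum_n a_nt^n=\prod_{m\ge1}\zeta(t^m)^{1/2}.
\end{equation}
Put $\tau=1/q$ and $\beta=q/4r$, so that $n=\beta s^2$ and $1+\tau=1/2\beta$. The right side of \eqref{eq:an} is $(1-qt)^{-1/2}$ times a function analytic for $|t|<\sqrt\tau$. Consequently
\begin{equation}\label{eq:Cstar}
 s\,\tau^na_n\longrightarrow C_*:=\frac{(1-\tau^2)^{-r/2}}{\beta\sqrt{2\pi}}\prod_{m\ge2}\zeta(\tau^m)^{1/2}.
\end{equation}

\subsection{Characters as Hermite polynomials}\label{ssec:hermite}
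For $g\in\Sp(2k)$ set
\[
 z_m(g)=\big(\tr g^m+\mathbf 1_{\{m\text{ even}\}}\big)/\sqrt m .
\]
As $k\to\infty$, all joint moments of the $z_m$ converge to those of independent standard Gaussians $Z_m$ \cite{DS}.

Let $\Lambda$ be the ring of symmetric functions with its usual inner product, and let $\xi_m=p_m/\sqrt m$ be the normalized power sums. The Schur functions form one orthonormal basis of $\Lambda$, and the monomials $\prod_m\xi_m^{j_m}/\sqrt{j_m!}$ form another. For a real sequence $z$, expand the following formal series in both bases:
\begin{equation}\label{eq:Phi}
 \Phi_z:=\exp\sum_m\big(z_m\xi_m-\tfrac12\xi_m^2\big)
 =\sum_\lambda S_\lambda(z)\,\sch_\lambda
 =\sum_{(j_m)}\prod_m h_{j_m}(z_m)\frac{\xi_m^{j_m}}{\sqrt{j_m!}} .
\end{equation}
This defines polynomials $S_\lambda$; the $h_j$ are the orthonormal Hermite polynomials. In $k$ variables, $\Phi_{z(g)}$ becomes $\prod_{i<j}(1-x_ix_j)\prod_i\det(1-x_ig)^{-1}$. By the symplectic Cauchy identity \cite{Su} this equals $\sum_\lambda\chi_\lambda(g)\sch_\lambda(x_1,\dots,x_k)$. Thus
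\begin{equation}\label{eq:Schi}
 S_\lambda(z(g))=\chi_\lambda(g)\qquad\text{if }\ell(\lambda)\le k .
\end{equation}
By Mehler's formula,
\[
 A(t,z):=\Big(\sum_jt^jh_j(z)^2\Big)^r=(1-t^2)^{-r/2}e^{b(t)z^2/2},\qquad b(t)=\frac{2rt}{1+t}.
\]
Define $T_n(z)=\sum S_{\lambda_1}(z)^2\cdots S_{\lambda_r}(z)^2$, the sum being over all $r$-tuples of partitions of total size $n$. Comparing norms in \eqref{eq:Phi} degree by degree gives
\begin{equation}\label{eq:T}
 \sum_nT_n(z)t^n=\prod_{m\ge1}A(t^m,z_m).
\end{equation}
Also $\EE A(t,Z_1)=(1-t^2)^{-r/2}(1-b(t))^{-1/2}=\zeta(t)^{1/2}$ for $0\le t<\tau$. So by \eqref{eq:an},
\begin{equation}\label{eq:ET}
 \EE\, T_n(Z)=a_n .
\end{equation}

\subsection{The formula}

\begin{proposition}\label{prop:exact}
The number of multicurves of length $n$ with $D\le k$ is
\[
 a_{n,k}=\sum_{|\lambda_1|+\dots+|\lambda_r|=n}\ \int_{\Sp(2k)}\chi_{\lambda_1}^2\cdots\chi_{\lambda_r}^2\,dg .
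\]
\end{proposition}

\begin{proof}
Call a class of diagrams on the $2r$ blocks \emph{balanced} if $\lambda_a=\lambda_{a^{-1}}$ for every letter $a$. By Lemma~\ref{lem:count}, the right side counts the balanced classes with $n$ chords and $D\le k$. By \eqref{eq:helly}, it suffices to show that sending $\Gamma$ to the class of $M(\Gamma)$ is a bijection from multicurves of length $n$ onto balanced classes with $n$ chords.

If removing an edge divides a subtree $Y$ into $Y_1$ and $Y_2$, then $M_Y(\Gamma)^i=M_{Y_i}(\Gamma)$. The diagram at any single vertex is a translate of $M(\Gamma)$. Taking $Y$ to be one edge, we see from \eqref{eq:inverse} that $\sigma_{a^{-1}}=\sigma_a^{-1}$ in $M(\Gamma)$. So its class is balanced.

Suppose that $M(\Gamma)\sim M(\Gamma')$. By Lemma~\ref{lem:glue} and induction, $M_Y(\Gamma)\sim M_Y(\Gamma')$ for every finite subtree $Y$. Given a primitive class $\delta$, let $Y$ be a segment of one of its axes, and let $B,C$ be the blocks of the two edges that continue this axis. Only finitely many strands pass through a given vertex. So when $Y$ is long, the chords from $B$ to $C$ are exactly the strands on this axis, for both multicurves. The permutation they form has shape $\mu(\delta)$. By Lemma~\ref{lem:knuth}(a), $\mu(\delta)$ is the same for $\Gamma$ and $\Gamma'$. The map is therefore injective.

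Finally, by Lemma~\ref{lem:count} and \eqref{eq:Schi}, the total number of balanced classes with $n$ chords is $\int_{\Sp(2k)}T_n(z(g))\,dg$ for every $k\ge n$. Letting $k\to\infty$ and using \eqref{eq:ET}, we find that this number is $a_n$. So the map is onto.
\end{proof}

\section{Weak Convergence for Multicurves}\label{sec:weak}

Throughout this section $x$ is fixed and $k=\lfloor s+\frac12xs^{1/3}\rfloor$. Constants may depend on $x$ and $r$, and $n$ is large. Our goal is the following.

\begin{proposition}\label{prop:multi}
$a_{n,k}/a_n\to F_1(x)$.
\end{proposition}

By \eqref{eq:Schi}, the integrand in Proposition~\ref{prop:exact} is $T_n(z(g))$ with those terms removed in which some partition has more than $k$ rows. We first find the integral of $T_n$, which concentrates where $|\tr g|=s+O(1)$. We then show that the removed terms are negligible.

\subsection{Tilting the Haar measure}
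On $\Sp(2k)$ define
\[
 d\nu_n=e^{sz_1-s^2/2}\,dg,\qquad y_1=z_1-s,\qquad y_m=z_m\quad(m\ge2).
\]
For a finitely supported real sequence $u$ put $\norm u=\sum m^2|u_m|$.

\begin{lemma}\label{lem:laplace}
We have $\int e^{\sum u_my_m}d\nu_n=e^{\sum u_m^2/2}\Delta_n(u)$, where $\Delta_n(u)\to F_1(x)$ for each $u$, and
\[
 \Delta_n(u)\le\exp\big\{C(1+\norm u)^{7/4}\big\}
\]
with $C$ independent of $n$ and $u$.
\end{lemma}

\begin{proof}
Weyl's integration formula expresses the Laplace transform of the traces as a Toeplitz minus Hankel determinant. An identity of Basor and Ehrhardt \cite[Proposition 4.1, case (III)]{BE} for that determinant reads
\[
 \int_{\Sp(2k)}e^{\sum f_m\tr g^m}dg=\exp\Big\{\tfrac12\sum mf_m^2-\sum f_{2m}\Big\}\det\big(I-(\psi_{i+j+2})_{i,j\ge k}\big),
\]
where $\sum\psi_jw^j=\exp\{-\sum f_m(w^m-w^{-m})\}$. Take $f_1=s+u_1$ and $f_m=u_m/\sqrt m$ for $m\geq2$. Replacing $w$ by $-w$ does not change the determinant, and it turns the last generating function into $e^{s(w-1/w)}\varphi(w)$, where
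\[
 \varphi(w)=\sum_l\varphi_lw^l=\exp\Big\{-\sum_m(-1)^m\frac{u_m}{\sqrt m}(w^m-w^{-m})\Big\}.
\]
Note that $|\varphi|=1$ on the unit circle and $\sum\varphi_l=\varphi(1)=1$. Since $e^{s(w-1/w)}=\sum J_j(2s)w^j$, the asserted formula holds with
\[
 \Delta_n(u)=\det(I-H),\qquad H=\sum_l\varphi_lH_{2k+2-l},\qquad H_d=\big(J_{d+i+j}(2s)\big)_{i,j\ge0}.
\]

Write $j=2s+\xi s^{1/3}$. The uniform asymptotics of Bessel functions \cite[\S\S10.19--10.20]{DLMF} give $s^{1/3}J_j(2s)=\Ai(\xi)+o(1)$ for bounded $\xi$, and $s^{1/3}|J_j(2s)|\le Ce^{-\xi}$ for $\xi$ bounded below. Regard matrices as operators on $L^2(0,\infty)$ with step kernels of mesh $s^{-1/3}$. Then, for fixed $l$, $H_{2k+2-l}$ converges to $\mathcal A_x$ in Hilbert--Schmidt norm, and its trace converges to $\int_0^\infty\Ai(x+2\xi)d\xi=\tr\mathcal A_x$.

Since $\sum_jJ_j(2s)^2=1$, changing $d$ by one changes the Hilbert--Schmidt norm of $H_d$ by at most $1$, and changing $d$ by two changes its trace by at most $1$. For $d=2k+2-l$ both quantities are therefore $O(1+|l|)$. By dominated convergence, $H\to\mathcal A_x$ in Hilbert--Schmidt norm and $\tr H\to\tr\mathcal A_x$. These two facts imply $\det(I-H)\to F_1(x)$.

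The matrix $H$ is a real Hankel matrix with a smooth unimodular symbol, so it is a self-adjoint trace class contraction. Hence
\[
 \det(I-H)\le e^{-\tr H}\le\exp\Big\{C\sum_l(1+|l|)|\varphi_l|\Big\}.
\]
By the Cauchy--Schwarz inequality the last sum is at most a constant times the Sobolev norm of $\varphi$ of order $7/4$. The Sobolev norms of orders $1$ and $2$ are $O(1+\norm u)$ and $O((1+\norm u)^2)$, and interpolation gives $O((1+\norm u)^{7/4})$.
\end{proof}

\begin{corollary}\label{cor:gauss}
Under $\nu_n$, the law of $(y_1,\dots,y_d)$ converges weakly to $F_1(x)$ times the standard Gaussian measure, for each $d$. If $0\le c_m<1$ and $c_m\to0$ geometrically, then $\int\exp\{\frac12\sum c_my_m^2\}\,d\nu_n$ is bounded in $n$.
\end{corollary}

\begin{proof}
The first assertion follows from the convergence of the Laplace transforms. For the second, apply Lemma~\ref{lem:laplace} with $u_m=\sqrt{c_m}Z_m$ for $m\le m_0$, average over $Z$, and let $m_0\to\infty$. By Cauchy--Schwarz, $\norm u^2\le C\sum m^2\sqrt{c_m}Z_m^2$. As $7/4<2$, for every $\varepsilon>0$ the integral is at most
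\[
 C_\varepsilon\,\EE\exp\Big\{\tfrac12\sum\big(c_m+\varepsilon m^2\sqrt{c_m}\big)Z_m^2\Big\}.
\]
This is finite when $\varepsilon$ is small.
\end{proof}

\subsection{A local limit estimate}
Write $A(t,z)=\sum_jA_j(z)t^j$. The coefficients are nonnegative and $b(\tau)=1$. So the equation
\[
 \tau^jA_j(z)=(1-\tau^2)^{-r/2}e^{z^2/2}\,\pi_z(j)
\]
defines a probability distribution $\pi_z$ on the nonnegative integers. Its generating function is
\begin{equation}\label{eq:mgf}
 \sum_j\pi_z(j)e^{wj}=\Big(\frac{1-\tau^2}{1-\tau^2e^{2w}}\Big)^{r/2}e^{z^2\Psi(w)},\qquad\Psi(w)=\frac{b(\tau e^w)-1}2 .
\end{equation}
Here $\Psi(w)=\beta w+\frac12\alpha^2w^2+O(w^3)$, with $\alpha^2=r\tau(1-\tau)/(1+\tau)^3>0$.

\begin{lemma}\label{lem:llt}
For fixed $d$, locally uniformly in $y$,
\[
 s\,\pi_{s+y}(n-d)\longrightarrow G(y):=(2\pi\alpha^2)^{-1/2}e^{-2\beta^2y^2/\alpha^2}.
\]
For every $\delta>0$ there are $C<\infty$ and $0<c<\frac12$ such that $s\,\pi_{s+y}(n-d)\le Ce^{-cy^2+\delta d}$ whenever $0\le d\le n$ and $0\le s+y\le3s$.
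\end{lemma}

\begin{proof}
From $\operatorname{Re}(1+t)^{-1}=\frac12+\frac12(1-|t|^2)|1+t|^{-2}$ we get
\[
 \operatorname{Re}\Psi(\varepsilon+i\theta)\le\Psi(\varepsilon)-c'\theta^2
\]
for $|\theta|\le\pi$ and small real $\varepsilon$. Invert \eqref{eq:mgf} along the segment $w=\varepsilon+i\theta$, with $z=s+y$. Taking $\varepsilon=0$ and $\theta=\omega/s$, dominated convergence gives the limit $(2\pi)^{-1}\int e^{2i\beta y\omega-\alpha^2\omega^2/2}d\omega=G(y)$.

For general small $\varepsilon$ the same inversion gives
\[
 \pi_z(n-d)\le\frac C{1+z}\exp\big\{\varepsilon\beta(z^2-s^2)+\varepsilon d+C\varepsilon^2s^2\big\}.
\]
Take $\varepsilon=-\kappa y/s$ with $\kappa>0$ small. Since $|y|\le2s$ and $z^2-s^2=y(z+s)$, the exponent is at most $-\kappa\beta y^2/2+2\kappa d$. Finally $s/(1+z)\le1+|y|$, and this factor is absorbed by the Gaussian one.
\end{proof}

\subsection{The main term}
Let $R_d(y)\ge0$ be $\tau^d$ times the coefficient of $t^d$ in $\prod_{m\ge2}A(t^m,y_m)$. It is a polynomial in $y_2,\dots,y_d$. The map $g\mapsto-g$ reverses the sign of $z_1$ and preserves $T_n$ and each $\chi_\lambda^2$. We may therefore integrate over $\{z_1\ge0\}$ and double the result. On this set $z_1\le2k\le3s$, and by \eqref{eq:T},
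\begin{equation}\label{eq:U}
 s\tau^nT_n\,dg=(1-\tau^2)^{-r/2}\sum_{d=0}^nU_{n,d}\,d\nu_n,\qquad
 U_{n,d}=e^{y_1^2/2}\,s\,\pi_{s+y_1}(n-d)\,R_d(y).
\end{equation}
Set $U_{n,d}=0$ where $z_1<0$.

Choose $\delta>0$ so that $\tau_1=\tau e^{2\delta}$ satisfies $\tau_1^2<\tau$. Then $R_d\le e^{-2\delta d}\prod_{m\ge2}A(\tau_1^m,y_m)$, and Lemma~\ref{lem:llt} gives
\begin{equation}\label{eq:dom}
 U_{n,d}\le Ce^{-\delta d}\,\Omega,\qquad\Omega=\exp\Big\{\tfrac12\sum c_my_m^2\Big\},
\end{equation}
with $c_1=1-2c$ and $c_m=b(\tau_1^m)<1$ for $m\ge2$. By Corollary~\ref{cor:gauss}, $\int\Omega^{1+\varepsilon}d\nu_n$ is bounded for some $\varepsilon>0$. So the $U_{n,d}$ are uniformly integrable, and the same corollary with Lemma~\ref{lem:llt} yields
\[
 \int U_{n,d}\,d\nu_n\longrightarrow F_1(x)\,\EE\big[e^{Z_1^2/2}G(Z_1)\big]\,\EE R_d(Z)=\frac{F_1(x)}{2\beta\sqrt{2\pi}}\,\EE R_d(Z).
\]
By \eqref{eq:dom} we may sum over $d$, and $\sum_d\EE R_d(Z)=\prod_{m\ge2}\zeta(\tau^m)^{1/2}$. Therefore
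\begin{equation}\label{eq:main}
 s\tau^n\int_{\Sp(2k)}T_n\,dg\longrightarrow C_*F_1(x).
\end{equation}

\subsection{Proof of Proposition~\ref{prop:multi}}
In view of \eqref{eq:Cstar} and \eqref{eq:main}, it remains to discard the partitions with more than $k$ rows. The reason this is possible is that each $\lambda_e$ typically has about $n/r$ boxes and $2\sqrt{n/r}$ rows, while $k\sim2\sqrt{rn/q}$ and $q<r^2$.

Let $v\in\Lambda^{\otimes r}$ be the part of $\Phi_{z(g)}^{\otimes r}$ of degree $n$, so that $T_n=\norm v^2$. Let $\Pi$ be the orthogonal projection onto the span of those $\sch_{\lambda_1}\otimes\dots\otimes\sch_{\lambda_r}$ for which some $\ell(\lambda_e)>k$. We must show that
\begin{equation}\label{eq:rows}
 s\tau^n\int_{z_1\ge0}\norm{\Pi v}^2dg\longrightarrow0 .
\end{equation}
Write $v=\sum_dv_d$, where $v_d$ has total degree $n-d$ in the $r$ copies of $\xi_1$. The $v_d$ are orthogonal, and $s\tau^n\norm{v_d}^2dg$ is the $d$th term of \eqref{eq:U}. For any $d_0$,
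\[
 \norm{\Pi v}^2\le2(d_0+1)\sum_{d\le d_0}\norm{\Pi v_d}^2+2\sum_{d>d_0}\norm{v_d}^2 .
\]
By \eqref{eq:dom} and uniform integrability, the terms with $d>d_0$ and the region $|y_1|>R$ contribute arbitrarily little when $d_0$ and then $R$ are large. It is thus enough to prove, for fixed $d$ and $R$, that $\norm{\Pi v_d}\le o(1)\norm{v_d}$ uniformly on $\{|y_1|\le R\}$.

Factor $v_d=ww'$, where $w'$ has degree $d$ and involves only the $\xi_m$ with $m\ge2$, and
\[
 w=\sum_{j_1+\dots+j_r=n-d}h_{j_1}(z_1)\cdots h_{j_r}(z_1)\,\mathbf e_j,\qquad
 \mathbf e_j=\bigotimes_{e=1}^r\frac{\xi_1^{j_e}}{\sqrt{j_e!}} .
\]
Then $\norm{v_d}=\norm w\,\norm{w'}$. Fix $\theta$ with $1<\theta<r^2/q$.

Consider first the terms with some $j_e>\theta n/r$. Take $r$ independent random variables with law proportional to $\tau^jh_j(z_1)^2$. The share of $\norm{v_d}^2$ carried by these terms is the probability that one of the variables exceeds $\theta n/r$, given that their sum is $n-d$. Each variable has as generating function the $r$th root of \eqref{eq:mgf}, so the unconditional probability is $O(e^{-cn})$ by Chernoff's bound. The conditioning event has probability at least $c/s$ by Lemma~\ref{lem:llt}. So the share tends to zero.

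Now suppose that all $j_e\le\theta n/r$. The squared Schur coefficients of $\xi_1^j/\sqrt{j!}$ form the Plancherel measure. Under it, $\ell(\lambda)$ is distributed as the length of the longest decreasing subsequence of a random permutation of $j$ letters. This length is stochastically increasing in $j$, and it exceeds $(2+\varepsilon)\sqrt j$ with probability $O(e^{-c\sqrt j})$ \cite{DZ}. Our choice of $\theta$ gives $k-d\ge(2+\varepsilon)\sqrt{\theta n/r}$ for some $\varepsilon>0$. Hence the part of $\mathbf e_j$ in which some partition has more than $k-d$ rows has norm $O(e^{-c\sqrt n})$.

Multiplication by $w'$ adds $d$ boxes, and so at most $d$ rows. In the monomial basis one sees that its operator norm in degrees at most $n$ is $O(n^d)\norm{w'}$. Thus $\norm{\Pi(\mathbf e_jw')}=O(n^de^{-c\sqrt n})\norm{w'}$. There are at most $(n+1)^r$ terms, each with coefficient at most $\norm w$ in absolute value. This proves \eqref{eq:rows}. \qed

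\section{From Multicurves to a Single Geodesic}\label{sec:single}

\subsection{Windows}
Let $X=X_1\cdots X_n$ be a uniformly random reduced word. It is a stationary Markov chain whose $m$-step transition probabilities are $(2r)^{-1}+O(q^{-m})$; compare \cite[\S4]{CL}. Put $L=\lceil(\log n)^2\rceil$. For $L\le i\le n-L$, the \emph{window} $W_i$ is the unordered pair of words
\[
 X_{i+1}X_{i+2}\cdots X_{i+L}\quad\text{and}\quad X_i^{-1}X_{i-1}^{-1}\cdots X_{i-L+1}^{-1}.
\]
Likewise the window of a chord of $M(\Gamma)$ consists of the first $L$ letters of its two ends. Words of length $L$ inherit the cyclic order of the ends of the tree. Say that two windows \emph{cross} if their four words are distinct and the two pairs are linked. Two chords whose four words are distinct cross exactly when their windows do. Let $D^*$ be the greatest number of pairwise crossing windows of $X$.

With probability $1-O(n^2q^{-L})$, all the words in all the windows of $X$ are distinct. Indeed, reading from left to right, two subwords of length $L$ at given different positions agree with probability at most $q^{-L}$. The same bound holds for two disjoint subwords to be inverse to each other. Overlapping subwords cannot be inverse to each other, since their union would be a reduced word equal to its own inverse.

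\begin{lemma}\label{lem:couple}
Let $\Gamma$ be either $\gamma_n$ or a uniformly random multicurve of length $n$. Then $\Gamma$ can be coupled with $X$ so that, with probability tending to $1$, all but at most $(\log n)^4$ chords of $M(\Gamma)$ can be assigned distinct indices $i$ for which their window is $W_i$.
\end{lemma}

\begin{proof}
Consider the multicurve, and let $c(\Gamma)$ be its number of components. A given class of length $l$ occurs at least $j$ times with probability $a_{n-jl}/a_n$, and there are $O(q^l/l)$ classes of length $l$. By \eqref{eq:Cstar},
\[
 \EE\,c(\Gamma)\le C\sum_{m=1}^n\frac1m\Big(\frac n{n-m+1}\Big)^{1/2}=O(\log n).
\]

Condition on the components of length less than $4L$, and on the lengths $l_1,l_2,\dots$ of the others. The long components then form a uniformly random multiset with these lengths. A fraction $O(lq^{-l/2})$ of the classes of length $l$ are not primitive, and there are at most $n$ components. So, up to an error $o(1)$ in total variation, the long components are distinct and primitive, and are represented by independent uniform cyclically reduced words of lengths $l_1,l_2,\dots$.

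Erase the last $L$ letters of each of these words. Also cut consecutive pieces of lengths $l_1,l_2,\dots$ from $X$, and erase the last $L$ letters of each piece. By the estimate on transition probabilities, both lists are within $O(nq^{-L})$ in total variation of a list of independent uniform reduced words. Couple them to agree. Then each component, long or short, has at most $4L$ unassigned chords, and $4Lc(\Gamma)\le(\log n)^4$ with probability tending to $1$. For $\gamma_n$ the argument is the same, with a single component.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Removing one chord or one window lowers the largest crossing by at most one. So in either coupling of Lemma~\ref{lem:couple}, by \eqref{eq:helly},
\begin{equation}\label{eq:close}
 \PP\big\{|D(\Gamma)-D^*|\le(\log n)^4\big\}\longrightarrow1 .
\end{equation}
Proposition~\ref{prop:multi} says that $2s^{-1/3}(D(\Gamma)-s)$ converges in distribution to $F_1$ for the random multicurve. Since $(\log n)^4=o(s^{1/3})$, the same holds for $D^*$, and then for $D(\gamma_n)$. \qed

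\subsection{Proof of Theorem~\ref{thm:indep}}
A self-intersection of a primitive geodesic $\gamma$ is an $F$-orbit of pairs of crossing axes. If the two axes share $m$ vertices, the orbit contains exactly $m$ pairs through $o$. So $N(\gamma)$ is the sum of $1/m$ over the crossing pairs of chords of $M(\gamma)$. For two crossing windows, $m$ is determined by the windows; let $I(W,W')=1/m$ in this case, and $I(W,W')=0$ otherwise. In the coupling of Lemma~\ref{lem:couple}, with probability tending to $1$,
\[
 N(\gamma_n)=\sum_{i<j}I(W_i,W_j)+O(n(\log n)^4).
\]

As in \cite{CL}, use the Hoeffding decomposition $I(W,W')=\bar I+f(W)+f(W')+I_0(W,W')$, in which $f$ and $I_0$ are bounded and have mean zero in each variable. Expand the second moment of $\sum_{i<j}I_0(W_i,W_j)$. A quadruple of indices contributes $O(q^{-L})$ if one of its members is more than $3L$ from the other three, and there are $O(n^2L^2)$ other quadruples. Hence $n^{-3/2}N(\gamma_n)$ differs from
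\[
 S=n^{-1/2}\sum_jf_j,\qquad f_j=f(W_j),
\]
by a deterministic quantity and an error tending to zero in probability. Put $Y=2s^{-1/3}(\min(D^*,2s)-s)$. By \eqref{eq:CL}, \eqref{eq:close} and Theorem~\ref{thm:main}, it suffices to show that
\begin{equation}\label{eq:factor}
 \EE\big[e^{i\theta S}h(Y)\big]-\EE e^{i\theta S}\;\EE h(Y)\longrightarrow0
\end{equation}
for every real $\theta$ and bounded Lipschitz $h$. We use Stein's argument for locally dependent sums.

Let $S_j$ and $Y_j$ be defined like $S$ and $Y$, after discarding the windows whose index is within $3L$ of $j$. Up to $O(q^{-L})$ in total variation, $f_j$ is independent of $(S_j,Y_j)$. Fix a pairwise crossing family of $\min(D^*,2s)$ windows. Each of its members is discarded for at most $6L+1$ values of $j$, so
\[
 n^{-1/2}\sum_j|Y-Y_j|=O(n^{-1/2}Ls^{2/3})=O(Ln^{-1/6}).
\]
Thus $\phi(\theta)=\EE[e^{i\theta S}h(Y)]$ satisfies, locally uniformly in $\theta$,
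\begin{align*}
 \phi'(\theta)&=in^{-1/2}\sum_j\EE\big[f_j\big(e^{i\theta S}h(Y)-e^{i\theta S_j}h(Y_j)\big)\big]+o(1)\\
 &=in^{-1/2}\sum_j\EE\big[f_j\big(e^{i\theta S}-e^{i\theta S_j}\big)h(Y)\big]+o(1)
 =-\theta\,\EE\big[\Theta e^{i\theta S}h(Y)\big]+o(1),
\end{align*}
where $\Theta=n^{-1}\sum_{|j-l|\le3L}f_jf_l$. The last step uses $|S-S_j|=O(Ln^{-1/2})$.

The variance of $\Theta$ is $O(L^3/n)$, and its mean is $\operatorname{Var}S+o(1)$. Hence $\phi'(\theta)=-\theta(\operatorname{Var}S)\phi(\theta)+o(1)$, and integrating,
\[
 \phi(\theta)=e^{-\theta^2\operatorname{Var}S/2}\,\EE h(Y)+o(1).
\]
Comparing this with the case $h=1$ gives \eqref{eq:factor}. \qed

\end{document}
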